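# Dependence of the critical heat capacity of the 2D Ising model on lattice size and shape

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the 2D Ising model with free boundary conditions on a lattice of $N$ spins that fills an arbitrary simply connected Lipschitz domain. We prove that at the Onsager point $\beta_0$ the heat capacity equals $(4\beta_0^2/\pi)(\ln N-B)+o(1)$, and we find the constant $B$ for every shape. This constant obeys a sharp isoperimetric inequality:
$$B\ge 1+\frac{\pi}{2}+\frac{\pi^2}{6}+\ln\frac{\pi}{8}-2\gamma=2.1265\ldots,$$
with equality only for the disc. We also prove that, for every shape and large $N$, the heat capacity at any higher temperature is smaller than at the Onsager point. The maximum is shifted to lower temperatures by at least a constant times $N^{-1/2}$, and there is a peak at exactly this order of distance. For rectangles our bounds on $B$ take a closed form and enclose the published numerical values.

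## 1. Introduction

The partition function of the infinite square lattice was calculated by Onsager [1]. On a finite lattice the logarithmic singularity of the heat capacity turns into a peak, whose height and position depend on the size, the shape and the boundary conditions. Exact asymptotics are known for the torus [2], the infinite strip [3] and the Brascamp–Kunz cylinder [4]; see also [5]. These examples show that scaling alone does not fix the shift of the peak. On the torus its sign depends on the aspect ratio, and for the Brascamp–Kunz conditions its expected leading term is absent.

Free boundaries on all sides are harder to treat. Landau [6] studied them by the Monte Carlo method. Kryzhanovsky, Malsagov and Karandashev [7] computed the free energy of $l\times l$ squares with $l\le10^3$. They described the peak by the empirical laws
$$\beta_c\approx\beta_0\Big(1+\frac5{4l}\Big),\qquad C_c\approx\frac{4\beta_c^2}{\pi}(\ln N-1.7808),\tag{1}$$
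and generalized the Onsager formula with two fitting parameters. Wu, Izmailian and Guo [8] obtained precise numerical values of the constant term of the heat capacity at $\beta_0$ for five rectangles, and left its dependence on the shape open. Baxter [9] and Hucht [10] derived exact expressions for the rectangle, and Hucht calculated its Casimir scaling functions. For general domains, Hongler, Smirnov, Chelkak and Izyurov [11–13] found the limits of the critical energy correlations at separated interior points. The heat capacity also involves close points and points near the boundary, so it does not follow directly from these limits.

In the present paper we treat all simply connected Lipschitz shapes, with no fitting parameters. Our purpose is to find the constant term of the critical heat capacity, the shape that makes it largest, and the direction in which the peak is shifted.

## 2. Basic expressions

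For a finite subgraph $\Lambda$ of the square lattice with $N$ sites and $N_b$ bonds, the partition function, the energy dispersion and the heat capacity are
$$Z=\sum_{s}\exp\Big(\beta\sum_{\langle ij\rangle}s_is_j\Big),\qquad \sigma^2=\frac1N\frac{\partial^2\ln Z}{\partial\beta^2},\qquad C=\beta^2\sigma^2 .$$

**Infinite lattice.** Let $\beta_0=\frac12\ln(1+\sqrt2)$ and $\mu=4(\beta_0-\beta)$. We use two classical results for $\mu\downarrow0$. The Onsager solution gives
$$\sigma_\infty^2=\frac8\pi\Big(\ln\frac{4\sqrt2}{\mu}-1-\frac\pi4\Big)+o(1).\tag{2}$$
For fixed $t>0$, the covariance of the products $s_is_j$ on two bonds at distance $t/\mu$ is [14]
$$\frac{\mu^2}{\pi^2}\big(K_1(t)^2-K_0(t)^2+o(1)\big),\tag{3}$$
where $K_0,K_1$ are modified Bessel functions.

**Kac–Ward formula.** Let $T$ be the following matrix on the directed bonds of $\mathbb Z^2$. Its entry $(e,e')$ is $e^{i\alpha/2}$ if $e'$ continues $e$ with a turn $\alpha\in\{0,\pm\pi/2\}$, and zero otherwise. At each site $T$ acts by a Hermitian $4\times4$ circulant with double eigenvalues $1\pm\sqrt2$. Hence, as in [16],
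$$\|T\|=u_0:=1+\sqrt2=\coth\beta_0 .$$

Let $T_\Lambda$ be the submatrix corresponding to $\Lambda$, and put $u=\coth\beta$. The Kac–Ward formula [15,16], which also holds with bond-dependent couplings, reads
$$Z=2^N(\sinh\beta)^{N_b}\det(u-T_\Lambda)^{1/2}.\tag{4}$$
With $R=(u-T_\Lambda)^{-1}$ and primes denoting derivatives in $\beta$, it gives
$$\sigma^2=\frac{N_b}{N}u'+\frac{u''}{2N}\operatorname{Tr}R-\frac{u'^2}{2N}\operatorname{Tr}R^2.\tag{5}$$
We assign to each site its east and north bonds with both orientations. Thus $R(\mathbf x,\mathbf y)$ is a $4\times4$ block.

**Geometry.** Let $\Omega$ be a bounded simply connected domain of area $|\Omega|$, and let $\langle\cdot\rangle$ denote the area average over $\Omega$. For $z\in\Omega$, let $\varphi_z$ map the unit disc $\mathbb D$ conformally onto $\Omega$ with $\varphi_z(0)=z$. We define the conformal radius $r$ and two symmetric kernels by
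$$r(z)=|\varphi_z'(0)|,\qquad \tau(z,w)=|\varphi_z^{-1}(w)|^2,\qquad k(z,w)=\frac{(1-\tau)^2}{\tau\,r(z)r(w)}.$$
For $z\ne w$ in $\mathbb D$, we define a real-linear map of $\mathbb C=\mathbb R^2$ by
$$G(z,w)\alpha=\frac1\pi\Big(\frac{\alpha}{1-z\bar w}+\frac{\bar\alpha}{z-w}\Big).\tag{6}$$
Its two terms are multiples of the Szegő and Garabedian kernels.

## 3. Conditions on the lattice

We fix a bounded simply connected Lipschitz domain $\Omega$ and a conformal map $\varphi:\mathbb D\to\Omega$. The graph $\Lambda=\Lambda_l$ consists of the sites and bonds on and inside a simple closed lattice path. We assume that the enclosed region differs from $l\Omega$ only within a bounded distance of $l\,\partial\Omega$. The squares of [7] are a special case.

Then $N=|\Omega|l^2+O(l)$. A boundary layer of bounded width contains $O(l)$ sites, and $O(a)$ of them lie in any disc of radius $a\ge1$. Constants in $O(\cdot)$ and $\lesssim$ do not depend on $l$.

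We use the following theorem ([12], [13, Theorem 1.2]; the normalization is that of [11]). Take $\beta=\beta_0$, distinct points $\zeta_1,\dots,\zeta_n\in\mathbb D$ with $n\ge2$, and bonds at bounded distance from the points $l\varphi(\zeta_j)$. Then $l^n$ times the joint cumulant of the products $s_is_j$ on these bonds tends to
$$-\frac12\prod_j|\varphi'(\zeta_j)|^{-1}\sum\operatorname{tr}\big[G(\zeta_{j_1},\zeta_{j_2})\cdots G(\zeta_{j_n},\zeta_{j_1})\big],\tag{7}$$
where the sum is over the $(n-1)!$ cyclic orders. This is the cumulant form of the Pfaffian formula in those papers. Free and plus boundary conditions are related by duality, which reverses the sign of each centered energy. For $n=2$, expression (7) equals $k(\varphi(\zeta_1),\varphi(\zeta_2))/\pi^2$.

## 4. Results

**Theorem 1 (critical value).** *As $l\to\infty$,*
$$C(\beta_0)=\frac{4\beta_0^2}{\pi}\big(\ln N-B(\Omega)\big)+o(1),\tag{8}$$
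*where, with Euler's constant $\gamma$,*
$$B(\Omega)=\ln\frac{|\Omega|}8+\frac\pi2-2\gamma-\lim_{\eta\to0}\Big[\frac1{\pi|\Omega|}\iint_{|z-w|>\eta}k\,dA\,dA+2\ln\eta\Big].\tag{9}$$

To compare shapes we introduce a scale-invariant number and a constant:
$$D(\Omega)=\ln\frac{|\Omega|}\pi-2-2\langle\ln r\rangle,\qquad B_\circ=1+\frac\pi2+\frac{\pi^2}6+\ln\frac\pi8-2\gamma .$$

**Theorem 2 (optimal shape).** *We have $D(\Omega)\ge0$, with equality only for discs, and*
$$\Big(\frac{\pi^2}6-1\Big)D(\Omega)\le B(\Omega)-B_\circ\le D(\Omega).\tag{10}$$
*Thus, for a given large number of spins, the disc has a larger critical heat capacity than any other fixed shape.*

To describe the neighborhood of $\beta_0$, put for $n\ge3$
$$g_n=\lim_{\chi\uparrow1}\int_{\mathbb D^n}\operatorname{tr}\big[G(\zeta_1,\zeta_2)\cdots G(\zeta_n,\zeta_1)\big]\prod_j\chi(\varphi(\zeta_j))\,|\varphi'(\zeta_j)|\,dA(\zeta_j),$$
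where $\chi$ runs over smooth cutoffs with compact support in $\Omega$. Define
$$\Phi(x)=-\frac2{|\Omega|}\sum_{n\ge3}(n-1)g_n(2x)^{n-2}.\tag{11}$$

**Theorem 3 (position of the peak).**

*(a) The series (11) converges near $0$ and extends to a meromorphic function on $\mathbb C$. Locally uniformly away from its poles,*
$$C(\beta_0+x/l)=\frac{4\beta_0^2}{\pi}\big(\ln N-B(\Omega)\big)+\beta_0^2\,\Phi(x)+o(1).\tag{12}$$

*(b) The function $\Phi$ is analytic and strictly increasing on $(-\infty,0]$, and $\Phi'(0)>0$.*

*(c) For large $l$ we have $C(\beta)<C(\beta_0)$ for all $0<\beta<\beta_0$. There is $c>0$ such that, for large $l$, every global maximum point $\beta_c$ of $C$ satisfies*
$$\beta_c\ge\beta_0+c/l,\qquad C(\beta_c)\ge C(\beta_0)+c .$$

*(d) The function $\Phi$ has a first positive zero $x_1$ and no poles on $[0,x_1]$. Let $x_*>0$ be the first point where it attains its maximum over this interval. Then both $C$ and $\sigma^2$ have a local maximum at $\beta_0+(x_*+o(1))/l$. The height of this peak of $C$ is given by (12) with $x=x_*$.*

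Theorems 1 and 3(a) are proved in Section 5, Theorem 2 in Section 6, and the rest of Theorem 3 in Section 7.

## 5. Generalized Onsager solution

We write $\|\cdot\|_p$ for Schatten norms. Their standard properties, and those of the regularized determinant $\det_3$, can be found in [17]. An operator is called accretive if its Hermitian part is nonnegative.

### 5.1. The boundary correction

Let $\beta_0/2\le\beta\le\beta_0$. The Fourier symbol of $u-T$ has determinant
$$(u^2-2u-1)^2+2u(u^2-1)(2-\cos k_1-\cos k_2).$$
At $u=u_0$ and $\mathbf k=0$ the symbol has rank two, so its adjugate vanishes there. Hence $R_\infty=(u-T)^{-1}$ is a finite combination of first differences of the massive lattice Green function and of $(u-u_0)$ times this function. The standard Green function estimates give
$$|R_\infty(\mathbf x,\mathbf y)|\lesssim\frac{e^{-c\mu|\mathbf x-\mathbf y|}}{1+|\mathbf x-\mathbf y|},\qquad |\hat R_\infty(\mathbf k)|\lesssim\frac1{\mu+|\mathbf k|}.\tag{13}$$
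At $\beta_0$ we define $R_\infty$ as the entrywise limit. The expansion of the lattice potential kernel then gives
$$R_\infty(\mathbf x,\mathbf y)=h(\mathbf x-\mathbf y)+O(|\mathbf x-\mathbf y|^{-2}),\tag{14}$$
where $h$ is odd, smooth away from $0$, and homogeneous of degree $-1$.

Let $P$ be the projection on the directed bonds of $\Lambda$, and put $X=PR_\infty P$ and $W=R-X$. For fixed $\eta>0$, a subscript $\eta$ means that a kernel is cut off, sharply or smoothly, to distances at most $\eta l$.

**Lemma 1.** *Uniformly in $\beta_0/2\le\beta\le\beta_0$,*
$$\|X\|_3\lesssim l,\qquad\|X_\eta\|_3\lesssim\eta^{1/3}l,\qquad\|W\|_{3/2}\lesssim l .$$

*Proof.* Extend $R$ by zero and put $P^\perp=1-P$. Then
$$(u-T)R=P-P^\perp TR,\qquad R(u-T)=P-RTP^\perp .$$
Multiply these identities by $R_\infty$ and insert the second into the first. The result is
$$W=YVY',\qquad V=P^\perp TRTP^\perp-P^\perp TP .$$
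Here $Y=PR_\infty\Pi$ and $Y'=\Pi R_\infty P$, where $\Pi$ projects on a boundary layer of bounded width that supports $V$.

To bound $V$, take $\xi=P^\perp\xi$ and $\psi=RT\xi$. Then $u\psi=PT(\psi+\xi)$, so
$$u^2\|\psi\|^2+\|P^\perp T(\psi+\xi)\|^2\le u_0^2(\|\psi\|^2+\|\xi\|^2).$$
Since $u\ge u_0$, we get $\|P^\perp T\psi\|\le2u_0\|\xi\|$. Hence $\|V\|\le3u_0$.

Now split $X$ and $Y$ into dyadic pieces on which $1+|\mathbf x-\mathbf y|\asymp a$, with $a\lesssim l$. By (13) and the Schur test, a piece of $X$ has operator norm $O(a)$ and squared Hilbert–Schmidt norm $O(l^2)$. For a piece of $Y$ or $Y'$ these bounds are $O(\sqrt a)$ and $O(l)$.

Apply $\|A\|_3^3\le\|A\|\,\|A\|_2^2$ to each piece and sum over $a$. This gives the bounds for $X$, together with
$$\|Y\|_3,\ \|Y'\|_3\lesssim\sqrt l,\qquad\|Y_\eta\|_3,\ \|Y'_\eta\|_3\lesssim\eta^{1/6}\sqrt l .\tag{15}$$
Hölder's inequality gives the bound for $W$. ∎

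Lemma 1 implies
$$|\operatorname{Tr}W|\le(2N_b)^{1/3}\|W\|_{3/2}=o(N),\qquad|\operatorname{Tr}R^2-\operatorname{Tr}X^2|\lesssim l^2 .$$
Next compare $\operatorname{Tr}X^2$ with the corresponding infinite-lattice sum. They differ by the pairs of bonds with one member in $\Lambda$ and the other outside. By (13), such pairs at distance $\asymp a$ contribute $O(la)$ for $a\le l$, and $O(l^2e^{-c\mu a})$ for $a>l$. Therefore (5) gives
$$\sigma^2(\beta)=\sigma_\infty^2(\beta)+O(1),\qquad 0<\beta\le\beta_0-1/l.\tag{16}$$
For $\beta\le\beta_0/2$ this holds because both dispersions are bounded. Indeed, $N^{-1}\ln\det(1-vT_\Lambda)$ is analytic and locally uniformly bounded in $|v|<1/u_0$.

### 5.2. The continuum limit

Set $\beta=\beta_0$ and $\omega=-u'(\beta_0)$. Identify each site $\mathbf x$ with the square of side $1/l$ at $\mathbf x/l$. Let $\mathcal R_l=\mathcal X_l+\mathcal W_l$ be the integral operator on $L^2(\mathbb C;\mathbb C^4)$ with the piecewise constant kernel $\frac12\omega l\,(X+W)(\mathbf x,\mathbf y)$. Apart from a zero summand, it is unitarily equivalent to $\omega R/2l$. It is accretive because $\|T_\Lambda\|\le u_0$.

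**Lemma 2.** *Every sequence $l\to\infty$ has a subsequence along which $\mathcal X_l\to\mathcal X$ in $\|\cdot\|_3$ and $\mathcal W_l\to\mathcal W$ in $\|\cdot\|_2$. The kernel of $\mathcal X$ is $\frac\omega2h(z-w)$ on $\Omega^2$. The kernels of $\mathcal W_l$ converge locally uniformly on $\Omega^2$ to a continuous kernel.*

*Proof.* The statement on $\mathcal X_l$ follows from (14) and the bound on $X_\eta$.

Using smooth cutoffs, replace $W$ by $(Y-Y_\eta)V(Y'-Y'_\eta)$. By (15), this changes $\mathcal W_l$ by $O(\eta^{1/6})$ in $\|\cdot\|_{3/2}$, and hence in $\|\cdot\|_2$. For large $l$ it does not change the kernel at points farther than $2\eta$ from $\partial\Omega$.

By (14), the modified kernel equals $a_l(z)Vb_l(w)+O_\eta(1/l)$ on $\Lambda/l$. Here $a_l$ and $b_l$ have $O(l)$ entries, each equal to $l^{-1/2}$ times a translate of a fixed smooth function. Since $V$ is bounded, these kernels are uniformly bounded and uniformly Lipschitz. The Arzelà–Ascoli theorem and a diagonal argument in $\eta$ complete the proof. ∎

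Put $\mathcal R=\mathcal X+\mathcal W$. Consider the mean of the two bond products assigned to a site. Differentiating (4) in the bond couplings shows that $l^n$ times the cumulant of these means at $n\ge2$ distinct sites is
$$-\tfrac12\sum\operatorname{tr}\big[\mathcal R_l(z_{j_1},z_{j_2})\cdots\mathcal R_l(z_{j_n},z_{j_1})\big].$$
Thus the cyclic sums of the kernel of $\mathcal R$ are given by (7). In particular,
$$-\tfrac12\operatorname{tr}\mathcal R(z,w)\mathcal R(w,z)=k(z,w)/\pi^2.\tag{17}$$

For $n\ge3$, integration against a cutoff $\chi$ gives
$$\operatorname{Tr}(\chi\mathcal R)^n=\operatorname{Tr}(M_\chi G)^n,\qquad M_\chi=(\chi\circ\varphi)|\varphi'|.\tag{18}$$
To justify this, note that on compact sets both kernels are $O(|z-w|^{-1})$. The integrals therefore converge absolutely. They equal the traces because the short-distance parts are small in $\|\cdot\|_3$, by the dyadic estimate of Lemma 1. Letting $\chi\uparrow1$, we find $\operatorname{Tr}\mathcal R^n=g_n$ for every subsequence.

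### 5.3. Proof of Theorem 1

We first calculate the short-distance part of (5) on the infinite lattice:
$$S(a,\beta)=2u'+\frac{u''}2\operatorname{tr}R_\infty(0,0)-\frac{u'^2}2\sum_{|\mathbf x|\le a}\operatorname{tr}R_\infty(0,\mathbf x)R_\infty(\mathbf x,0).$$
For $\beta<\beta_0$ we have $S(\infty,\beta)=\sigma_\infty^2(\beta)$. Put $a=\varepsilon/\mu$ and let $\mu\to0$. By (3), (13) and dominated convergence,
$$\sigma^2_\infty(\beta)-S(a,\beta)\to\frac8\pi\int_\varepsilon^\infty t(K_1^2-K_0^2)\,dt=\frac8\pi\Big(\ln\frac2\varepsilon-\gamma-1\Big)+o_\varepsilon(1).$$

By the resolvent identity and (13), the symbols of $R_\infty$ at $\beta$ and at $\beta_0$ differ by $O\big(\mu|\mathbf k|^{-1}(\mu+|\mathbf k|)^{-1}\big)$. This is $O(\sqrt\mu)$ in $L^{4/3}$. By the Hausdorff–Young inequality, the kernels differ by $O(\sqrt\mu)$ in $\ell^4$. Hölder's inequality then gives
$$S(a,\beta)-S(a,\beta_0)=O(\sqrt{\mu a})+o(1)=O(\sqrt\varepsilon)+o(1).$$
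Using (2) and letting $\varepsilon\to0$, we obtain
$$S(a,\beta_0)=\frac8\pi\Big(\ln(2\sqrt2\,a)+\gamma-\frac\pi4\Big)+o(1),\qquad a\to\infty.\tag{19}$$

Now split the double sum $\operatorname{Tr}R^2$ in (5) at distance $\eta l$. We compare its short-distance part with the infinite-lattice sum. After division by $N$ there are three errors:

- The terms $XW$ give $O(\eta^{1/3})$, by Lemma 1.
- The terms $WW$ give $O\big(\iint_{|z-w|\le2\eta}|\mathcal W_l|^2\big)$. Its limit in $l$ tends to zero with $\eta$, by Lemma 2.
- The missing pairs with one member outside $\Lambda$ give $O(\eta)$.

In the long-distance part the kernels converge in $L^2$, so (17) applies. Hence
$$\sigma^2(\beta_0)=S(\eta l,\beta_0)+\frac4{\pi^2|\Omega|}\iint_{|z-w|>\eta}k\,dA\,dA+\text{error},$$
where the error vanishes as $l\to\infty$ and then $\eta\to0$. With (19), this gives (8) and (9). The limit in (9) is evaluated in Section 6. ∎

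### 5.4. Proof of Theorem 3(a)

Put $m=2l(u-u_0)/\omega$ and $F_l(m)=\ln\det_3(1+m\mathcal R_l)$. Regularized determinants are used in a similar way for near-critical dimers in [18]. Formula (4) gives the exact identity
$$\ln\frac{Z(\beta)}{Z(\beta_0)}=N_b\ln\frac{\sinh\beta}{\sinh\beta_0}+\frac m2\operatorname{Tr}\mathcal R_l-\frac{m^2}4\operatorname{Tr}\mathcal R_l^2+\frac12F_l(m).$$

By Section 5.1, $\operatorname{Tr}\mathcal R_l=O(l)$ and $\operatorname{Tr}\mathcal R_l^2=O(\ln l)$. The first three terms therefore have third $\beta$-derivative $O(l^2\ln l)$. Between $\beta_0$ and $\beta_0+x/l$, their contribution to $\sigma^2$ changes by $O(l^{-1}\ln l)$.

In this window $m=-2x+O(1/l)$. By Lemma 2, $\det_3(1+m\mathcal R_l)\to\det_3(1+m\mathcal R)$ locally uniformly in $\mathbb C$. The limit is determined by the numbers $g_n$, so the whole sequence converges. With $F=\ln\det_3(1+m\mathcal R)$ we get
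$$\sigma^2(\beta_0+x/l)-\sigma^2(\beta_0)\to\Phi(x)=\frac2{|\Omega|}F''(-2x).\tag{20}$$
The Taylor series of this function is (11). Since $\sigma^2=O(\ln l)$ here, multiplication by $\beta^2$ gives (12). The convergence holds for complex $x$, so derivatives converge too. ∎

## 6. Optimal shape

We prove Theorem 2. By scale invariance we may take $|\Omega|=\pi$.

### 6.1. A local formula

Write
$$\sqrt{\varphi_z'(\zeta)/\varphi_z'(0)}=\sum_{n\ge0}a_n\zeta^n,\qquad q(z)=\sum_{n\ge1}\frac{|a_n|^2}{n(n+1)},\qquad\theta=\langle q\rangle .$$
The substitution $w=\varphi_z(\zeta)$ turns $k\,dA(w)$ into $|\sum a_n\zeta^n|^2(|\zeta|^{-2}-1)\,dA(\zeta)$. Hence
$$J_\eta(z):=\frac1\pi\int_{|w-z|>\eta}k\,dA(w)=2\ln\frac{r(z)}\eta-1+q(z)+o(1).$$

By Koebe's theorem, the omitted set of $\zeta$ contains the disc of radius $\frac14\min(1,\eta/r)$ and lies in the disc of radius $4\eta/r$. Thus $|J_\eta-2\ln^+(r/\eta)|\le q+O(1)$. The function $\ln r$ is integrable because $r\asymp\operatorname{dist}(\cdot,\partial\Omega)$. Inequality (23) below shows that $\theta\le1$. By dominated convergence, the limit in (9) equals $2\langle\ln r\rangle-1+\theta$.

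For the unit disc, $r_\circ=1-|z|^2$ and $|a_n|=|z|^n$. In the variable $t=-\ln(1-|z|^2)$ the normalized area element is $e^{-t}dt$, and
$$\langle\ln r_\circ\rangle=-1,\qquad q_\circ(t)=1-\frac t{e^t-1},\qquad\theta_\circ=\sum_{n\ge1}\frac1{n(n+1)^2}=2-\frac{\pi^2}6 .$$
Substitution in (9) gives
$$B-B_\circ=D-(\theta-\theta_\circ).\tag{21}$$
For (10) it therefore suffices to prove that $0\le\theta-\theta_\circ\le\theta_\circ D$.

We transport $r$ and $q$ to $\mathbb D$ by $\varphi$ and use the hyperbolic measure $d\nu=dA/(\pi r_\circ^2)$. Averages over $\Omega$ become integrals against the probability measure $r^2d\nu$. Put $\kappa_\delta=(1-\tau)^2/\max(\tau,\delta)$, which is a decreasing function of the hyperbolic distance. The same substitution as above gives
$$\int\kappa_\delta(z,w)r(w)\,d\nu(w)=r(z)\big(c_\delta+q_\delta(z)\big).\tag{22}$$
Here $c_\delta$ is the term $n=0$, which does not depend on $\Omega$, and $q_\delta\uparrow q$ as $\delta\downarrow0$.

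### 6.2. Upper bound on $\theta$

Let $r^*$ be the radial decreasing rearrangement of $r$ with respect to $\nu$. The Riesz rearrangement inequality on the hyperbolic plane [19, Ch. 7] says that $\iint\kappa_\delta\,r(z)r(w)\,d\nu\,d\nu$ does not decrease when $r$ is replaced by $r^*$. Moreover,
$$2r^*(z)r^*(w)\le r^*(z)^2\frac{r_\circ(w)}{r_\circ(z)}+r^*(w)^2\frac{r_\circ(z)}{r_\circ(w)} .$$
Apply (22) to $\Omega$ and to the disc, cancel $c_\delta$, and let $\delta\to0$. For radial functions $d\nu=e^tdt$, so
$$\theta\le\int_0^\infty q_\circ(t)p(t)\,dt,\qquad p=(r^*)^2e^t .\tag{23}$$
The function $p$ is a probability density.

Kulikov's theorem [20, Theorem 2.1], which builds on [21], states the following. If $f$ is holomorphic in $\mathbb D$ and $r=|f|(1-|z|^2)$ tends to zero at the circle, then $\lambda(1+\nu\{r>\lambda\})$ is nonincreasing on $(0,\max r)$. We apply it with $f=\varphi'$. At the level $\lambda=r^*(t)$ we have $1+\nu\{r>\lambda\}=e^t$. Hence $p(t)e^t=(r^*e^t)^2$ is nondecreasing in $t$. This has two consequences.

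First, $p$ is a mixture of the densities $e^{-(t-a)}1_{t>a}$. It is thus the density of $\xi+a$, where $\xi$ is a standard exponential variable and $a\ge0$ is independent of $\xi$. The function $q_\circ$ is concave, because $t/(e^t-1)$ is convex. Since $q_\circ(0)=0$, integration by parts gives $\mathbb Eq_\circ'(\xi)=\mathbb Eq_\circ(\xi)=\theta_\circ$. Therefore (23) yields
$$\theta\le\mathbb E\big[q_\circ(\xi)+a\,q_\circ'(\xi)\big]=\theta_\circ(1+\mathbb Ea).\tag{24}$$

Second, $p(t)\le\bar p(t):=\int_t^\infty p$. Hence $\int p\ln p\le\int p\ln\bar p=-1$. Since $2\langle\ln r\rangle=\int p(\ln p-t)\,dt$, we obtain
$$D=-2-\int p\ln p+(1+\mathbb Ea)\ge\mathbb Ea\ge0.\tag{25}$$

Inequalities (24) and (25) give $\theta-\theta_\circ\le\theta_\circ D$.

If $D=0$, then $a=0$ and $\max r=1$. At a maximum point $z$ write $\varphi_z=z+\sum b_n\zeta^n$. Then $|b_1|=1$ and $\sum n|b_n|^2=|\Omega|/\pi=1$. Thus $\varphi_z$ is linear and $\Omega$ is a disc.

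### 6.3. Lower bound on $\theta$

On holomorphic functions on $\mathbb D^2$ consider the nonnegative form
$$Q(f,g)=\iint f\bar g\;r_\circ(z)r_\circ(w)\,\kappa_\delta\,d\nu\,d\nu .$$
If $Q(f,f)<\infty$, averaging over simultaneous rotations gives $Q(f,1)=Q(1,1)f(0,0)$. The form is invariant under $f\mapsto\sqrt{\phi'(z)\phi'(w)}\,f(\phi(z),\phi(w))$ for every automorphism $\phi$ of $\mathbb D$. Hence
$$Q(f,e_b)=Q(1,1)f(b,b),\qquad e_b=\frac1{(1-\bar bz)(1-\bar bw)}.$$

Let $\tilde f(z)=f(z,z)$. The functions $\tilde e_b$ are the reproducing kernels of the Bergman space of $\mathbb D$ with measure $dA/\pi$. Thus $Q(f,g)=Q(1,1)(\tilde f,\tilde g)$ whenever $g$ is a finite combination of the $e_b$. Such $\tilde g$ are dense in the Bergman space, so the Cauchy–Schwarz inequality gives
$$Q(f,f)\ge Q(1,1)\|\tilde f\|^2 .$$

Take $f=\sqrt{\varphi'(z)\varphi'(w)}$, for which $\|\tilde f\|^2=|\Omega|/\pi=1$. By (22), $Q(f,f)=c_\delta+\langle q_\delta\rangle$, and $Q(1,1)$ is the same quantity for the disc. Letting $\delta\to0$ gives $\theta\ge\theta_\circ$. This completes the proof of Theorem 2. ∎

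## 7. Position of the peak

### 7.1. A three-point inequality

Let $M\ge0$ be smooth with compact support in $\mathbb D$. The operator $G$ is accretive for the real inner product. Indeed, the first kernel in (6) is positive definite, and the second contributes zero by antisymmetry.

Hence $\psi+G(M\psi)=0$ implies $\int M|\psi|^2=0$, and then $\psi=0$. The operator $GM$ is compact on $L^p$ for $1<p<2$, so we can define
$$G_M=(1+GM)^{-1}G .$$
The function $\psi=G_M(\cdot,w)\alpha$ is smooth away from $w$, and near $w$ it equals $\bar\alpha/\pi(z-w)$ up to a logarithmic error. It satisfies
$$\bar\partial\psi=-M\bar\psi\quad(z\ne w),\qquad\sqrt z\,\psi\in\mathbb R\quad(|z|=1).\tag{26}$$

The $2\times2$ matrix $G(w,z)$ is the adjugate of $G(z,w)$. Taking the adjugate of a $2\times2$ matrix is linear and reverses products. By the Neumann series and analyticity in $t\ge0$, the kernel $G_{tM}$ has the same property.

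**Lemma 3.** *For distinct $z_1,z_2,z_3\in\mathbb D$ and $G_{ij}=G_M(z_i,z_j)$,*
$$\operatorname{tr}G_{12}G_{23}G_{31}\le0 .$$

The proof uses Smirnov's primitive of the square of a fermion [22], whose massive version was studied by Park [23], and Vekua's similarity principle [24]. The cancellation of poles is modeled on Melnikov's symmetrization of the Cauchy kernel [25]. Closely related questions about the Szegő and Garabedian kernels arise in recent work on analytic capacity [26,27], which we do not use.

*Proof.* For $M=0$ and the points $0,a,b$, direct multiplication gives
$$\pi^3\operatorname{tr}G_{12}G_{23}G_{31}=-\frac{4(\operatorname{Im}a\bar b)^2}{|ab|^2}\Big(\frac1{|a-b|^2}-\frac1{|1-a\bar b|^2}\Big).\tag{27}$$
This is negative when $a\bar b$ is not real.

The trace for $tM$ is continuous in $t\ge0$ and in the three points, and the set of distinct triples is connected. It therefore suffices to show that the trace never vanishes when $M\not\equiv0$. The case $M=0$ then follows in the limit.

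*Step 1: $G_{ij}$ is invertible.* For a solution $\psi$ of (26), put $A=M\bar\psi/\psi$, with $A=0$ at the zeros of $\psi$. Define
$$v(z)=\frac1\pi\int\Big(\frac{A(\zeta)}{z-\zeta}+\frac{z\overline{A(\zeta)}}{1-z\bar\zeta}\Big)d^2\zeta .$$
The function $v$ is continuous, is real on the circle, and satisfies $\bar\partial v=A$. So $e^v\psi$ is meromorphic and obeys the boundary condition in (26).

A holomorphic function $f$ with this boundary condition vanishes, since $zf^2=|f|^2$ on the circle and $zf^2$ has mean zero. For $\psi=G_M(\cdot,w)\alpha$ with $\alpha\ne0$, it follows that $e^v\psi=G(\cdot,w)\alpha'$ with $\alpha'\ne0$. This function has no zeros in $\mathbb D$, because $|z-w|<|1-z\bar w|$.

*Step 2: cancellation of poles.* Suppose that the trace vanishes. A traceless $2\times2$ matrix is minus its adjugate, so
$$G_{12}G_{23}G_{31}+G_{13}G_{32}G_{21}=0 .$$
Choose $\alpha_1\ne0$, and put $\alpha_2=-G_{32}^{-1}G_{31}\alpha_1$ and $\alpha_3=-G_{23}^{-1}G_{21}\alpha_1$. These vectors are nonzero, and $\sum_{j\ne i}G_{ij}\alpha_j=0$ for each $i$. Define
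$$\psi_j=G_M(\cdot,z_j)\alpha_j,\qquad\psi=\sum_j\psi_j,\qquad\Psi=\psi^2-\sum_j\psi_j^2 .$$
At the pole of each $\psi_j$ the sum of the other two vanishes. Thus $\Psi$ and $|\psi|^2-\sum|\psi_j|^2$ are bounded. By (26) and the triangle inequality,
$$\bar\partial\Psi=-2M\Big(|\psi|^2-\sum_j|\psi_j|^2\Big)\ge-2M|\Psi| .\tag{28}$$

*Step 3: maximum principle.* Since $\bar\partial\Psi$ is real, there is a real function $H$ with $dH=\operatorname{Re}(\Psi\,dz)$. Its Laplacian is bounded, and (28) says that
$$\Delta H+4M|\nabla H|\ge0 .$$
On the circle, $z\Psi=|\psi|^2-\sum|\psi_j|^2$ is real. So $H$ is constant there, and its outward derivative is $z\Psi$.

If $H$ is not constant in $\mathbb D$, the strong maximum principle and Hopf's lemma give $z\Psi>0$ on the whole circle. But the real function $\sqrt z\,\psi$ changes sign after one turn, so it has a zero. At that point $z\Psi\le0$. We conclude that $\Psi\equiv0$.

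*Step 4: contradiction.* On a small disc without poles where $M>0$, relation (28) now gives $|\sum\psi_j^2|=\sum|\psi_j|^2$. Hence $\psi_2/\psi_1$ is real there. By (26) this ratio is also holomorphic, so it is a real constant $\lambda$.

The solution $\psi_2-\lambda\psi_1$ then vanishes on an open set. By the factorization in Step 1 it vanishes identically. This is impossible, because it has a pole at $z_2$. ∎

### 7.2. Proof of Theorem 3(b) and (c)

By (18), $\det_3(1+m\chi\mathcal R)=\det_3(1+mM_\chi G)$. For $m\ge0$, the third derivative of the logarithm of this function is
$$2\operatorname{Tr}(M_\chi G_{mM_\chi})^3,$$
which is nonpositive by Lemma 3.

Since $\mathcal R$ is accretive, $\det_3(1+m\mathcal R)\ne0$ for $m\ge0$. Letting $\chi\uparrow1$ gives $F'''(m)\le0$ for all $m\ge0$. At $m=0$ the integrand is nonpositive and, by (27), negative on an open set. Hence $F'''(0)<0$. By (20) and analyticity, this proves (b).

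For (c), formulas (2), (16) and (8) provide a constant $L$ such that $\sigma^2(\beta)<\sigma^2(\beta_0)$ for all $\beta\le\beta_0-L/l$ and large $l$.

Choose $\varepsilon>0$ with $\Phi'>0$ on $[-\varepsilon,\varepsilon]$. For large $l$, both $\sigma^2$ and $C$ increase strictly for $|x|\le\varepsilon$. On $[-L,-\varepsilon]$ the limit in (20) is at most $\Phi(-\varepsilon)<0$.

Thus $\sigma^2(\beta)<\sigma^2(\beta_0)$ for every $\beta<\beta_0$, and the same inequality follows for $C$. Every global maximum point therefore satisfies $\beta_c\ge\beta_0+\varepsilon/l$ and
$$C(\beta_c)\ge C(\beta_0)+\beta_0^2\Phi(\varepsilon)+o(1).\qquad∎$$

### 7.3. Proof of Theorem 3(d)

We show that $\Phi$ takes a negative value at some $x>0$ before any pole. If $\det_3(1+m\mathcal R)$ has a negative real zero, then $F''\to-\infty$ at the first such zero, and the claim holds. Assume that it has none, and let $\lambda_j$ be the eigenvalues of $\mathcal R$. They satisfy $\operatorname{Re}\lambda_j\ge0$.

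The operator $\mathcal X$ is accretive, being a limit of accretive operators. On a disc in $\Omega$, reflection in the center changes its sign, because $h$ is odd. So its Hermitian part vanishes on this disc, and by homogeneity it vanishes everywhere. Schur triangularization then gives
$$\sum_j(\operatorname{Re}\lambda_j)^2\le\|\mathcal W\|_2^2<\infty .$$

On the other hand, $\sum|\lambda_j|^2=\infty$. Otherwise $F''(m)=\sum\lambda_j^2[1-(1+m\lambda_j)^{-2}]$ would be bounded for $m\ge0$. This would contradict (2) and (16), which give $\Phi(x)=-\frac8\pi\ln|x|+O(1)$ as $x\to-\infty$.

For real $m\ne0$,
$$\frac{F(m)}{m^2}=\sum_j\Big[\frac{\ln|1+m\lambda_j|-m\operatorname{Re}\lambda_j}{m^2}+\frac{\operatorname{Re}\lambda_j^2}2\Big].$$
By $\ln(1+y)\le y$, the $j$-th term is at most $(\operatorname{Re}\lambda_j)^2$. As $m\to-\infty$ it tends to $(\operatorname{Re}\lambda_j)^2-|\lambda_j|^2/2$. Fatou's lemma gives $F(m)/m^2\to-\infty$. Since $F(0)=F'(0)=0$, the function $F''$ is negative at some $m<0$, as claimed.

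Thus $x_1$ exists and $0<x_*<x_1$. By analyticity, $x_*$ is a strict local maximum of $\Phi$. The locally uniform convergence in (12) and (20) now gives (d). ∎

## 8. Validation on rectangles

The Weierstrass function with periods $2$ and $2i\rho$ maps the rectangle $(0,1)\times(0,\rho)$ onto a half-plane. Therefore
$$r=\frac{2|\operatorname{Im}\wp(z)|}{|\wp'(z)|}=\frac2\pi\,\frac{|\vartheta_1(\pi x)\,\vartheta_1(i\pi y)|}{\vartheta_1'(0)\,|\vartheta_1(\pi z)|},\qquad z=x+iy,$$
where the nome of $\vartheta_1$ is $e^{-\pi\rho}$. Insert the product formula for $\vartheta_1$ and average $\ln r$, first over $x$ and then over $y$. This gives
$$\langle\ln r\rangle=-\ln\pi-2\sum_{n\ge1}\ln(1-e^{-2\pi n\rho})+\frac2\rho\int_0^\infty\ln(1-e^{-2\pi y})\,dy .$$
The integral equals $-\pi/12$, so
$$D=\ln(\pi\rho)-2+\frac\pi{3\rho}+4\sum_{n\ge1}\ln(1-e^{-2\pi n\rho}).\tag{29}$$

Wu, Izmailian and Guo [8, Table III] fitted $C(\beta_0)=(8\beta_0^2/\pi)\ln l+c_0+\dots$, where $l$ is the shorter side. In our notation $B=\ln\rho-\pi c_0/(4\beta_0^2)$. Table 1 compares their values with our bounds. These data are not used in the proofs.

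**Table 1.** The constant $B$ for rectangles: bounds from (10) and (29), and values converted from [8].

| $\rho$ | Lower bound | Value from [8] | Upper bound |
|---|---|---|---|
| 1 | 2.2455 | 2.3084 | 2.3110 |
| 2 | 2.3597 | 2.4838 | 2.4880 |
| 4 | 2.6379 | 2.9136 | 2.9194 |
| 8 | 3.0005 | 3.4751 | 3.4817 |
| 16 | 3.4053 | 4.1024 | 4.1094 |

All five values lie within the bounds and exceed $B_\circ\approx2.1266$. The closed expression $B_\circ+D$ reproduces them to within $0.2\%$.

## 9. Discussion and conclusions

Formula (12) is a finite-size Onsager solution for the critical window that holds for every simply connected Lipschitz shape and has no fitting parameters. It leads to three conclusions.

First, the shape enters the critical heat capacity mainly through the geometric mean of the conformal radius, and the disc is the unique optimum. Combining Theorems 1, 2 and 3(c), we obtain the sharp bound
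$$\max_{\beta\le\beta_0}C(\beta)\le\frac{4\beta_0^2}\pi(\ln N-B_\circ)+o(1).$$

Second, the shift of the peak to lower temperatures, observed for squares in [6,7], occurs for every shape in this class. Unlike on the torus, no choice of shape can reverse it or make it smaller than order $1/l$.

Third, the form of the laws (1) is exact for the peak in Theorem 3(d). The fitted numbers $5\beta_0/4$ and $1.7808$ are replaced by $x_*$ and $B-\frac\pi4\Phi(x_*)$. The heat capacity and the energy dispersion have the same $x_*$. The distance between these two peaks is therefore $o(1/l)$, whereas the fits of [7] give $\beta_0/4l$.

Some questions remain open. We have not evaluated $x_*$ numerically or estimated the rate of convergence. We have not excluded further, possibly higher, peaks at lower temperatures, so Theorem 3(d) concerns a local maximum, while Theorem 3(c) applies to the global one. We also do not know whether the disc maximizes the height of the peak.
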